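# Undirected Multicast Games: The Price of Stability Grows Almost Like log log n

Claude

*Autonomous unpublished manuscript*

**Abstract.** In an undirected multicast game, each of $n$ players chooses a path to a common root, and the cost of every edge is divided equally among its users. The price of stability compares the cheapest equilibrium with the cheapest network. For these games it is known to be $O(\log\log n)$, while the best published lower bound is a constant. Our main result is a lower bound of $\Omega(\log\log n/\log\log\log n)$. Hence the price of stability is $(\log\log n)^{1-o(1)}$. Our second result concerns the equilibria that minimize Rosenthal's potential, through which the upper bound is proved. We show that their worst-case inefficiency is exactly $\Theta(\log\log n)$.

## I. Introduction

When the users of a network share its cost, a designer can often propose a configuration but cannot enforce it. The proposal must then be an equilibrium, and the loss this causes is called the price of stability. Anshelevich et al. [2] showed that under equal cost sharing the loss in directed networks is exactly the $n$-th harmonic number. They left undirected networks open.

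We study undirected *multicast* games, in which all players have the same destination. Two questions arise:

1. How does the inefficiency of the best equilibrium grow with the number of players?
2. How inefficient is the equilibrium that minimizes the potential?

**Our Contribution.** Theorem 4.1 constructs multicast games in which every equilibrium costs $\Omega(\log\log n/\log\log\log n)$ times the optimum. This answers the first question up to a factor $\log\log\log n$, which we do not close. Theorem 5.1 answers the second question up to a constant factor. It also shows that the upper bound on the price of stability cannot be lowered by analyzing potential minimizers.

The approach has parallels in the study of covering games by Ramaswamy, Paccagnan and Marden [1]. They control the best equilibrium through chains of unilateral deviations along which the changes in potential cancel. They then match the resulting bound with instances in which private options are priced at the marginal share of a common resource. Our lower bound has features resembling both. Auxiliary players with such private options perform a long chain of deviations and end where they began. The only net effect is that a large group has moved onto an expensive edge.

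**Related Work.** For broadcast games, where every vertex hosts a player, the price of stability is constant [6], following earlier bounds in [4], [5]. For multicast games, Li [7] proved $O(\log n/\log\log n)$, and Freeman, Haney and Panigrahi [8] proved a constant bound on quasi-bipartite graphs. The best upper bound is due to Mamageishvili [9, Theorem 1]: in every undirected multicast game, every global minimizer of the potential costs at most $2\ln H(n)+13$ times the optimum. The best published lower bounds are $1.862$ for multicast games and $2.245$ for arbitrary terminal pairs [10].

Potential minimizers are the outcomes selected by log-linear learning, and their inefficiency was studied in [11], [12]. Kawase and Makino [11] proved a lower bound of $\Omega(\sqrt{\log\log n})$ for them, already in broadcast games.

Two ideas are borrowed. Pricing the private option of the $k$-th player at a $1/k$ share goes back to the directed example in [2]. Our recursive network resembles the diamond graphs of Imase and Waxman [13].

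**Organization.** Section II presents the model and Section III two preliminary lemmas. Section IV treats the price of stability and Section V treats potential minimizers. The Appendix contains two computations.

**Notation.** We write $H(k)=\sum_{j=1}^k 1/j$. The words *length* and *cost* of a path are synonyms.

## II. Model and Performance Metrics

A multicast game consists of an undirected graph with edge costs $c_e>0$, a root, and $n$ players. Each player chooses a simple path from her source to the root. The *load* $n_e$ is the number of players using $e$, and each of them pays $c_e/n_e$.

The *price* of a path for a player is $\sum_e c_e/(1+n_e')$, where $n'_e$ counts the other players on $e$. An *equilibrium* is a profile in which every player uses a path of minimum price. We sometimes describe a deviation by a walk, since removing its cycles only lowers its price.

The cost of a profile is the total cost of the used edges, and $\mathrm{OPT}$ is the minimum cost. Every minimizer of the potential $\Phi=\sum_e c_eH(n_e)$ is an equilibrium [3].

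Let $\mathrm{PoS}(n)$ be the supremum, over $n$-player multicast games, of the cost of the cheapest equilibrium divided by $\mathrm{OPT}$. Define $\mathrm{Pot}(n)$ in the same way with the cheapest minimizer of $\Phi$. By [9],
$$\mathrm{PoS}(n)\le \mathrm{Pot}(n)=O(\log\log n).\tag{1}$$
Both quantities are nondecreasing, because extra players can be placed on a pendant edge of negligible cost at the root.

## III. Preliminary Results

The first lemma is standard.

**Lemma 3.1.** *In an equilibrium, two paths that share a vertex coincide from that vertex on.*

*Proof.* Suppose the two continuations $P$ and $P'$ differ, and put $\sigma(P)=\sum_{e\in P}c_e/n_e$. Some edge of $P'$ is not on the first player's path, so her price for $P'$ is less than $\sigma(P')$. Hence $\sigma(P)<\sigma(P')$. The reverse inequality follows by symmetry. ∎

We next introduce players whose presence is optional. Let $\Gamma$ be a rooted network with at most $\mu$ *real* players, and glue $J$ copies of it at the root. Add at most $\kappa$ *auxiliary* players.

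Each auxiliary player has a new source vertex, her *hub*, and a set of non-root *entry points* in $\Gamma$. Her hub is joined by an edge of cost $b$ to each of her entry points in every copy. She also has a *home route*, of one of two kinds.

- A *single* player with parameter $\alpha$ has an edge of cost $b+\alpha$ from her hub to the root. Her *reservation price* is $\alpha$.
- A *pair* with parameters $\alpha,\alpha'$ and $\theta>0$ has a new vertex joined to the root at cost $2\theta$. The two hubs are joined to this vertex at costs $b+\alpha-\theta$ and $b+\alpha'-\theta$. The first player's reservation price is $\alpha$ while her partner is at home, and $\alpha+\theta$ otherwise. The same holds for the second player with $\alpha'$.

Thus going home costs $b$ plus the reservation price. Let $\Delta$ bound the total cost of $\Gamma$ and all the numbers $|\alpha|+2\theta$ and $|\alpha'|+2\theta$, with $\theta=0$ for a single player.

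**Lemma 3.2.** *If $b=6\kappa\mu\Delta$, then in every equilibrium no path passes through the hub of another player.*

*Proof.* Let $\kappa'\le\kappa$ be the number of hubs and $E$ the number of used edges incident to hubs. Each such edge costs at least $b-\Delta$.

An auxiliary player pays at most $b+\Delta$, and a real player pays at most $\Delta$. The real players who use hub edges come from at most $E$ copies. Therefore
$$E(b-\Delta)\le\kappa'(b+\Delta)+E\mu\Delta .$$
If $E\ge\kappa'+1$, this gives $b\le\kappa'\Delta+(\kappa'+1)(\mu+1)\Delta\le5\kappa\mu\Delta$, a contradiction. So every hub has exactly one used edge. ∎

In an equilibrium, each auxiliary player is therefore either at home or *active* in one copy. We say that an active player *starts* at the entry point she uses, and her *price* is the price from there to the root. We will use three consequences.

- An active player's price is at most her reservation price.
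- A player at home has no route from an entry point at less than her reservation price.
- An active player's path contains no second entry point of her own, since she would rather start there.

## IV. The Price of Stability

**Theorem 4.1.** *For every integer $A\ge20$ there is a multicast game with $\log\log n=O(A\log A)$ in which every equilibrium costs at least $(A/11)\,\mathrm{OPT}$. Consequently,*
$$\Omega\!\left(\frac{\log\log n}{\log\log\log n}\right)\le\mathrm{PoS}(n)\le O(\log\log n).$$

### A. Informal discussion

The network has $A$ levels. At each level, a large group can travel through the part of the network needed by the lower levels, or it can take a *bypass*. The optimum buys no bypass. We force every group onto a bypass, and each level then wastes a constant fraction of the optimum.

No member of a group would open a bypass alone. Suppose, however, that a group has not taken its bypass. The following chain of improving moves becomes available.

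1. *Keys* enter and make the last stretch of both routes cheap.
2. *Sensors* line up along the route of the group.
3. Each sensor who leaves home raises the reservation price of a partner, a *builder*. The builders line up along the bypass and open it step by step.
4. The group switches to the bypass.
5. The sensors, the builders and the keys go home, in that order.

The auxiliary players end at home, so one set of them serves all copies, and their cost is negligible. The formal proof is static: it shows that no equilibrium can stop anywhere along this chain.

### B. Construction

**The network.** Put $\eta=1/A$ and $p=200A$. Let $G_0$ be an edge of cost $w_0=200A$, whose two vertices are its *ends*. For $1\le i\le A$, put $\ell=w_{i-1}$. A *wing* of level $i$ has three distinguished vertices: an end, a *junction* $a$ and a *center* $x$. It consists of

- a *neck* of length $\eta\ell$ from the end to $a$;
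- a copy of $G_{i-1}$ with ends $a$ and $x$, called the *inner gap*;
- a path from $a$ to $x$, made of an *arm* of length $\eta\ell$ followed by a *bypass* of length $(1-\eta)\ell$.

The graph $G_i$ consists of two wings glued at $x$. A copy of $G_i$ is a *gap of level $i$*.

Put $w_i=2(1+\eta)w_{i-1}$. By induction, every simple path between the ends of $G_i$ has length $w_i$, and the distance from its first vertex increases at unit rate along it. Note that $\eta\ell\ge200$ at every level.

The network $\Gamma$ is $G_A$ with both ends identified with the root, together with the handles defined below. Edges are subdivided wherever a source or an entry point is placed.

The *height* of a point of an inner gap is its distance from $a$, minus one. The unique point of height $0$ is the *gate* of the wing.

**Parameters.** Let $q_1$ be the total cost of $G_A$, rounded up. Then $200A\,2^A\le q_1\le2^{O(A)}$. Given $q=q_i$, define the parameters of level $i$ as follows:
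$$M=q^p,\qquad R_1=q^{p-3},\qquad R_2=q^{p-6},\qquad \lambda=(1-\eta/4)\ell,$$
$$g(s)=\eta\ell+\min\{s,\lambda-s\}.$$
Starting from $j_0=M^3$ and $s_{j_0}=\lambda$, put
$$d_j=\frac{g(s_{j-1})}{400\,j\ln j},\qquad s_j=s_{j-1}-d_j .$$
Let $N$ be the last index with $s_N>0$, and set
$$K=N^2,\qquad \varepsilon_i=K^{-3},\qquad q_{i+1}=K^2 .$$

**Real players of level $i$.** Each gap has a *group* of $M$ players at its center. Each neck has $R_1$ equally spaced *residents*, and each arm has $R_2$.

The *bottom* of a neck is its end, and the bottom of an arm is $a$. The first resident is one spacing above the bottom, and the last is at the top. Let $r(y)$ be the number of residents of an arm at distance at least $y$ from $a$.

**Keys of level $i$.** Attach a pendant edge of cost $K^2$, a *handle*, to the gate of every wing. There are $K$ single auxiliary players, the *keys*. Their entry points are the free ends of all handles of level $i$. Key $k$ has reservation price
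$$\alpha_k=\frac{K^2}{k}+\frac{1+\eta\ell}{M+k}+2\varepsilon_i .\tag{2}$$

**Workers of level $i$.** For each $j_0+M\le j\le N$ there is a pair of auxiliary players, sensor $j$ and builder $j$. We call both of them *workers*. In every wing of level $i$:

- the entry points of sensor $j$ are all points of the inner gap at height $z_j=(1+\eta/8)s_{j-M}$;
- the entry point of builder $j$ is on the arm or the bypass, at distance $y_j=s_j+\min\{s_j,\eta\ell/4\}$ from $a$ along that path.

Larger indices are therefore closer to $a$.

Let $n_j(z)$ be the number of indices $j'\in[j,N]$ with $z_{j'}\ge z$. Let $m_j(y)$ be the number with $y_{j'}\ge y$. Define
$$S_j(Y)=\int_0^{z_j}\frac{dz}{Y+n_j(z)},\qquad B_j(Y)=\int_0^{y_j}\frac{dy}{Y+r(y)+m_j(y)},\qquad u_j=d_j\ln q .$$
The pair has $\theta=(p+16)u_j$, and its reservation prices are:

| | partner at home | partner active |
|---|---|---|
| sensor $j$ | $S_j(M)+u_j$ | $S_j(M)+(p+17)u_j$ |
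| builder $j$ | $B_j(0)-(p+15)u_j$ | $B_j(0)+u_j$ |

**Size.** The real players of levels below $i$ in one copy, together with all auxiliary players of those levels, number at most $q_i$. We call them the *background* of level $i$.

With $Q=q_{A+1}$, we may take $\mu=\kappa=Q$ and $\Delta=Q^3$ in Lemma 3.2. The game consists of $J=Q^7$ copies of $\Gamma$ and the auxiliary players of all levels.

The estimates we need are collected in the next lemma, which is proved in the Appendix.

**Lemma 4.1.** *For every worker index $j$ the following hold.*

1. *The numbers $d_j$ decrease, $Md_{j_0+1}\le q/M^2$, and $\ln N\le A^{1600}\ln(j_0+1)$.*
2. *Within $(0,z_N]$ the function $n_j$ is constant, and $z_N\le3(M+1)d_j$. Above $z_N$, it takes each value on an interval of length at most $3d_j$.*
3. *$S_j(q)\ge S_j(M)+(p+22)u_j$ and $B_j(2M)\ge B_j(0)-(p+14)u_j$.*
4. *All four reservation prices are less than $g(s_j)/(30j)$. Also $q/K+\varepsilon_i<u_j$ and $15d_j\le u_j$.*
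5. *The entry points of both workers are at distance at least $g(s_j)$ from the ends of their gap of level $i$. The distance to $x$ is at least $\lambda-s_j$ for the builder and at least $\lambda-s_j+\eta\ell/10$ for the sensor.*

### C. Proof of Theorem 4.1

Fix an equilibrium. We prove the following statement by downward induction on $i$.

> **$(I_i)$** In every copy, the edges of each gap of level $i$ are used only by players of levels at most $i$ who start inside it. From each end of the gap there is a path to the root that uses no edge of the gap and has price at most $\varepsilon_i$ for all these players.

Statement $(I_A)$ is immediate. Assume $(I_i)$. In the next four lemmas, gaps, wings, keys and workers are those of level $i$. Apart from keys and workers, a gap is used by at most $2M$ players.

**Lemma 4.2.** *The active keys, if there are any, are keys $1,\dots,k$ for some $k$. They start in a single wing $\beta$ and go from its gate to $a$ and down the neck. Every active worker starts in $\beta$ and descends. For a builder, this means that she goes straight down to $a$. For a sensor, it means that she reaches $a$ while staying below her initial height.*

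*Proof.* Let $k$ be the largest index of an active key. If fewer than $k$ keys used her handle, she would pay at least $K^2/(k-1)\ge K^2/k+1>\alpha_k$. So keys $1,\dots,k$ all use that handle.

Consider a gap containing an active worker, and let $j$ be the largest worker index in it. If the gap contains at most $j$ keys, all its loads are at most $4j$. That worker then pays at least $g(s_j)/(4j)$, contrary to Lemma 4.1(4). Hence workers occur only in the gap containing $\beta$, and their indices are less than $k$.

The loads in this gap are thus at most $3k+2M$. Any route from the gate other than the direct one has length at least $\ell/2$ inside the gap. Its price is at least
$$\frac{\ell}{6(M+k)}>\frac{2\eta\ell}{M+k}\ge\alpha_k-\frac{K^2}{k}.$$
So key $k$ takes the direct route. By Lemma 3.1, everyone who visits the junction of $\beta$ continues down its neck.

Suppose some active worker starts outside $\beta$ or does not descend. Choose one with the largest index $j$. We find a portion of her route, of length at least $g(s_j)/10$, that is used by no key and by no worker of larger index.

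- Suppose she avoids $x$. Then she starts in the other wing and leaves through its neck. Her route in that wing has length at least $g(s_j)$.
- Suppose she is a sensor who visits $x$. If she starts in $\beta$, she stays above her initial height until she reaches $x$, because every point at that height is an entry point of hers. In either wing, her route up to $x$ is the required portion, by Lemma 4.1(5).
- Suppose she is a builder who visits $x$. Her route up to $x$ has length at least $\lambda-s_j$. She cannot continue along a bypass, since she would then meet one of her entry points. So she crosses the top $\eta\ell/10$ of an inner gap, which lies above all entry points of sensors. These two pieces form the required portion.

The loads on this portion are at most $2j+2M\le3j$. She therefore pays at least $g(s_j)/(30j)$, a contradiction. ∎

**Lemma 4.3.** *Every resident goes down her neck, or down her arm and then the neck.*

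*Proof.* We treat necks first and arms second. Let the segment have $R$ residents, with spacing $\delta=\eta\ell/R$. By Lemma 3.1, those who go down form an initial part of the segment. Suppose the top $t\ge1$ residents go up.

After leaving the segment they travel a distance of at least $(1-\eta)\ell$ inside the wing to reach $x$. Anyone sharing an edge of this stretch follows them to $x$. That excludes the keys and workers by Lemma 4.2, as well as the group and the residents of the other wing. The number $Y$ of other users is thus at most $R_2+q$ for a neck and at most $q$ for an arm. In both cases $Y\le2R/q^3$.

The lowest of the $t$ residents pays at least $\delta H(t-1)+(1-\eta)\ell/(t+Y)$. By going down she would pay at most $\delta H(R)+\xi$, where $\xi$ bounds the price from the bottom of the segment. We may take $\xi=\varepsilon_i$ for a neck and $\xi=\eta\ell H(R_1)/R_1+\varepsilon_i$ for an arm.

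Use $H(R)-H(t-1)\le1+\ln(R/t)$ and multiply the equilibrium inequality by $(t+Y)/\ell$. This gives
$$1-\eta\le\eta\,\frac tR\Big(1+\ln\frac Rt\Big)+\eta\,\frac YR(1+\ln R)+\frac{2R\,\xi}{\ell}\le3\eta ,$$
which is false. ∎

All members of a group use the same path, by Lemma 3.1. Call a wing *bad* if the group at its center crosses its inner gap.

**Lemma 4.4.** *If some key is active, then $\beta$ is bad.*

*Proof.* Suppose that $\beta$ is not bad.

If sensors are active, let $j$ be their smallest index. At height $z$, the load on her route is at most $q+n_j(z)$. She therefore pays at least $S_j(q)$, which exceeds both of her reservation prices by Lemma 4.1(3). So all sensors are at home.

If builders are active, let $j$ be their smallest index. She pays at least $B_j(2M)\ge B_j(0)-(p+14)u_j$. This exceeds her reservation price, because her partner is at home. So all builders are at home.

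Now consider the last active key $k$. The unit segment from the gate to $a$ has load at most $q+k$. The neck has load at most $M+k+2R_1$. By (2), her price exceeds $\alpha_k$ by at least
$$\frac1{q+k}-\frac1{M+k}-\frac{2qR_1}{(M+k)^2}-2\varepsilon_i\ \ge\ \frac{M-q-2qR_1}{(M+k)^2}-\frac2{K^3}\ >\ 0 .$$
This is a contradiction. ∎

**Lemma 4.5.** *No wing is bad.*

*Proof.* Suppose some wing is bad. We proceed in four steps.

*Step 1: all keys are active in one bad wing.* In a bad wing the group passes through the gate and the neck. If keys $1,\dots,k-1$ are in that wing, then key $k$ can enter it at a price of at most $\alpha_k-\varepsilon_i$. Taking $k=1$ shows that some key is active. The wing $\beta$ is then bad by Lemma 4.4. The same observation, applied in $\beta$, shows that no key is at home.

The price from the gate or from $a$ to the root is now at most $q/K+\varepsilon_i$. This is less than every $u_j$. Let $P$ be the route of the group.

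*Step 2: every active sensor starts on $P$.* Otherwise, let $j$ be the smallest index of a sensor who does not. Let $z^*<z_j$ be the height at which she first meets $P$. Let $t$ be the number of indices $j'\in[j,N]$ with $z_{j'}>z^*$, and let $f$ be the number of active sensors of index less than $j$.

Those $f$ sensors start on $P$ above height $z_j$ and follow $P$. Before sensor $j$ meets $P$, the load on her route at a height $z\in(z^*,z_j)$ is at most $q+n_j(z)\le q+t$.

If $2t\le M+f$, then $q+t\le M+f$. She gains by starting on $P$ at height $z_j$, where she would share with at least $M+f$ others. Hence $M+f<2t$.

At a height $z<z^*$ we have $n_j(z)\ge t$, and the load on her route is at most $q+n_j(z)+2t$. By Lemma 4.1(2), her price is at least
$$S_j(q)-3d_j\sum_{h\ge t}\Big(\frac1h-\frac1{h+2t}\Big)-\frac{3(M+1)d_j}{t}\ \ge\ S_j(q)-15d_j .$$
By parts 3 and 4 of Lemma 4.1, this exceeds both of her reservation prices, a contradiction.

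*Step 3: all workers are active.* Let $j$ be the largest index of a sensor at home. The sensors of larger index all start on $P$. By entering on $P$, she would pay less than $S_j(M)+u_j$. So all sensors are active.

Next, let $j$ be the largest index of a builder at home. By Lemmas 4.2 and 4.3, she can enter $\beta$ at a price below $B_j(0)+u_j$. This is her reservation price, because her partner is active. So all builders are active.

*Step 4: the group is not in equilibrium.* The builder of index $j=j_0+M$ starts within distance $q/M^2$ of $x$. A member of the group can therefore take the bypass at a price of at most
$$q/M^2+B_j(0)+u_j\le 2q/M^2,$$
where we used Lemma 4.1(4). At present she crosses the top $\eta\ell/10\ge20$ of the inner gap, where the load is at most $M+q$. So she pays at least $10/M$, a contradiction. ∎

**Completing the induction.** By Lemmas 4.2, 4.4 and 4.5, all auxiliary players of level $i$ are at home, and every group of level $i$ uses a bypass. By Lemma 4.3, no player of level $i$ uses an inner gap. The loads in inner gaps are thus at most $q$.

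From $x$, the route of the group has price at most $q/M+\varepsilon_i$. From either junction, the neck gives a route of price at most $qH(R_1)/R_1+\varepsilon_i$. For $i\ge2$, both numbers are at most $q^{-3}\le\varepsilon_{i-1}$.

Crossing an inner gap from end to end has price at least $1/q$, which is larger. So no player uses an inner gap in which she does not start. This proves $(I_{i-1})$ when $i\ge2$. The conclusions above therefore hold at every level.

**Costs.** Put $W=2^Aw_0$. Each copy has $2^{A-i}$ gaps of level $i$, and each of them uses a bypass. The bypasses used at level $i$ in one copy cost
$$2^{A-i}(1-\eta)w_{i-1}\ge(1-\eta)W/2 .$$
So the equilibrium costs at least $JA(1-\eta)W/2$.

The copies of $G_0$, the necks and the arms connect all real players to the root. In one copy they cost
$$W+2\eta W\sum_{i=1}^A(1+\eta)^{i-1}\le(2e-1)W<4.5\,W .$$
All home routes together cost at most $\kappa(b+\Delta)\le JW/2$. Hence $\mathrm{OPT}\le5JW$, and the ratio is at least $A(1-\eta)/10\ge A/11$.

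**Number of players.** Lemma 4.1(1) gives $\ln q_{i+1}=4\ln N\le A^{O(1)}\ln q_i$. Since $n\le Q^8+Q$, we obtain $\log\log n=O(A\log A)$. Monotonicity of $\mathrm{PoS}(n)$ gives the lower bound for all large $n$. The upper bound is (1). ∎

## V. The Inefficiency of Potential Minimizers

In Section IV, the necks and arms must be short because the optimum pays for them. This is the source of the factor $\log\log\log n$. For potential minimizers, a different network avoids the loss.

**Theorem 5.1.** $\mathrm{Pot}(n)=\Theta(\log\log n)$.

### A. Construction

Fix $k\ge1$ and put $W_0=1000\cdot50^k$. Start with the interval $[0,W_0]$, and call $0$ its *leading* endpoint. In each of $k$ rounds, split every current interval as follows.

Let the interval have width $W$, and measure positions from its leading endpoint. Place a *long* terminal at $2W/5$ and *short* terminals at $hW/50$ for $h=1,\dots,19$. This creates twenty intervals of width $W/50$, whose leading endpoints are chosen arbitrarily. It also creates the interval $[2W/5,W]$, whose leading endpoint is $W$.

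The *line* is the path through $0$, all terminals and $W_0$, with distances as costs.

Each interval that is split also has a *port*. This is a new vertex at position $W/1000$, and it belongs to the leading endpoint. We call $W$ the width of the port.

Each terminal $v$ has a *stalk*, which is a path of new edges starting at $v$.

- The stalk first visits the ports of $v$ in order of nondecreasing width. Each visit is a *detour* of two edges, out to the port and back to a new vertex at the position of $v$.
- The stalk of a long terminal then passes through 19 new vertices, called *docks*, at the positions of the short terminals of its interval. It ends at the port of that interval.
- The stalk of a short terminal instead ends with an edge of cost $W/100$ to its dock.

Every other stalk edge costs the difference between the positions of its endpoints. Finally, $0$, $W_0$ and their ports are identified to form the root.

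Divide the terminals into $20k$ *layers*. Each round contributes a layer of long terminals, followed by one layer for each $h$. Every stalk then ends at the root or on a stalk of an earlier layer, so the stalks form a tree.

Let $D$ be the total cost of the graph. Then $D\le(k+1)W_0$, and there are at most $D$ terminals.

The *cell* of an interval consists of its line edges and the stalks of the terminals strictly inside it. It meets the rest of the graph only at the two endpoints and at those of their ports that lie in the interval.

Fix a terminal $v$, and let $T$ consist of the root and the stalks of earlier layers. On the stalk of $v$, let $\varphi$ be the distance from $v$ along the stalk. On $T$, let $\varphi$ equal the length of that stalk. An *excursion* is a path from a vertex $u$ of the stalk to a vertex $u'$ of the stalk or of $T$, such that:

- $\varphi(u')>\varphi(u)$;
- the path uses no edge of the stalk;
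- the path has no interior vertex on the stalk or in $T$.

**Lemma 5.1.** *Every excursion has length at least $(1+1/4000)\big(\varphi(u')-\varphi(u)\big)$.*

The proof is in the Appendix.

### B. Proof of Theorem 5.1

The upper bound is (1). For the lower bound, put $M_{20k+1}=1$ and $M_i=(DM_{i+1})^{10^5}$. Place $M_i$ players at each terminal of layer $i$. Then $\log\log n=O(k)$.

We claim that in every minimizer of $\Phi$ all players follow the tree of stalks. Assume this for the layers before $i$, and let $v$ be a terminal of layer $i$.

Every edge of $T$ has load at least $M_{i-1}$, and every other edge has load at most $DM_i$. A path inside $T$ has price at most $D/M_{i-1}$, while any edge outside $T$ has price at least $1/(DM_i)$. A minimizer is an equilibrium, so no path leaves $T$ after reaching it.

Each interval of the current round contains only one terminal of layer $i$, and its cell is attached to the rest of the graph only within $T$. So the edges outside $T$ that are used by the players at $v$ are shared with at most $q=DM_{i+1}$ other players.

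The players at $v$ use a common path. If it does not begin with their stalk, it contains an excursion. Put $s=\varphi(u')-\varphi(u)\ge1$. Move all $M_i$ players from the excursion to the corresponding part of the stalk, followed by a path in $T$ if $u'\in T$. The change in $\Phi$ is at most
$$sH(M_i)+1-\Big(1+\frac1{4000}\Big)s\,\big(H(M_i)-H(q)\big).$$
Here the term $1$ bounds the increase on $T$, which is at most $DM_i/M_{i-1}$. The change is negative, because $H(q)\le2\cdot10^{-5}H(M_i)$ and $H(M_i)\ge10^5$. This proves the claim.

The long stalks of each round cost at least $W_0/3$ in total. Every minimizer therefore costs at least $kW_0/3$. The line shows that $\mathrm{OPT}\le W_0$. ∎

## VI. Conclusions

The price of stability of undirected multicast games is $(\log\log n)^{1-o(1)}$, and the inefficiency of their potential minimizers is $\Theta(\log\log n)$. It remains to decide whether the factor $\log\log\log n$ in Theorem 4.1 is necessary. By Theorem 5.1, an upper bound of $o(\log\log n)$ would have to use equilibria that do not minimize the potential.

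## VII. Appendix

### A. Proof of Lemma 4.1

*Part 1.* The function $g$ is 1-Lipschitz, so one step changes it by a relative amount of at most $1/(400j\ln j)$. Hence
$$1<d_j/d_{j+1}\le1+3/j .$$
Since $j\ge M^3$, it follows that $d_{j-M+1}\le2d_j$ for every worker index $j$. The bound $Md_{j_0+1}\le q/M^2$ follows from $g\le q$. Finally,
$$\sum_{j=j_0+1}^N\frac1{400j\ln j}=\sum_{j=j_0+1}^N\frac{d_j}{g(s_{j-1})}\le2\int_0^\lambda\frac{ds}{g(s)}\le4\ln A ,$$
which gives the bound on $\ln N$.

*Part 2.* For $j'\ge j$, consecutive heights differ by $(1+\eta/8)d_{j'-M+1}\le3d_j$. Since $s_N\le d_{N+1}$, we also have $s_{N-M}\le2(M+1)d_j$. Hence $z_N\le3(M+1)d_j$.

*Part 3.* Consider the $M$ intervals between the heights $(1+\eta/8)s_{j-M+h}$, for $h=0,\dots,M$. Each has length at least $(1+\eta/8)d_j$, and $n_j\le h$ on the $h$-th interval from the top. Therefore
$$S_j(q)-S_j(M)\ge\Big(1+\frac\eta8\Big)d_j\sum_{h=1}^M\Big(\frac1{q+h}-\frac1{M+h}\Big)\ge\Big(1+\frac\eta8\Big)(p-2)u_j .$$
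This is at least $(p+22)u_j$, because $\eta p=200$.

For $y\ge\eta\ell/2$, the function $m_j$ takes each value on an interval of length at most $d_j$. For $y\le\eta\ell/2$, the corresponding length is at most $2d_j$, and $r(y)\ge R_2/2$. Hence
$$B_j(0)-B_j(2M)\le d_jH(2M)+2d_j\ln(1+4M/R_2)\le(p+14)u_j .$$

*Part 4.* We have $d_j\ge1/(2j\ln j)$. The part of either integral on which the count exceeds $j^2$ therefore contributes at most $q/j^2\le d_j$. Using the interval lengths above,
$$S_j(M)\le3d_jH(j^2)+4d_j\le7d_j\ln j,\qquad B_j(0)\le2d_jH(j^2)+d_j\le5d_j\ln j .$$
Also $(p+17)u_j\le d_j\ln j$, since $j\ge q^{3p}$. Every reservation price is thus at most
$$8d_j\ln j=\frac{g(s_{j-1})}{50j}<\frac{g(s_j)}{30j}.$$
The remaining inequalities follow from $K=N^2$ and $\ln q\ge15$.

*Part 5.* Both workers are at distance at least $s_j+\eta\ell$ from the end of their own wing, and farther from the other end. The builder's distance to $x$ is $\ell-y_j\ge\lambda-s_j$.

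For the sensor, note that $\ell-(1+\eta/8)\lambda\ge\eta\ell/8$ and $s_{j-M}-s_j\le1$. Her distance to $x$ is therefore
$$\ell-1-z_j\ge\eta\ell/8-2+\lambda-s_j\ge\lambda-s_j+\eta\ell/10 .\qquad∎$$

### B. Proof of Lemma 5.1

Every edge costs at least the difference between the positions of its endpoints. Positions are taken before the identification of the root.

On each side of a terminal, the widths of its ports decrease by a factor of at least $50$. So the detours to ports of width at most $W'$ have total length less than $0.005W'$.

Let $W$ be the width of the interval in which $v$ was placed, and measure positions from its leading endpoint. If $v$ is long, its ports have width at most $9W/25$ on the side facing $W$, and at most $W/50$ on the side facing $0$. Its detours then have total length at most
$$\frac2{1000}\cdot\frac{50}{49}\Big(\frac9{25}+\frac1{50}\Big)W<0.00078\,W .$$
There are four cases.

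*Case 1: $u'$ is a port of $v$, of width $W'$.* The excursion ends with the last edge of a long stalk. That edge has length $0.019W'$, whereas $\varphi(u')<0.005W'$.

*Case 2: $v$ is long and $u'$ is one of its docks.* Let $\delta\le W/2$ be the difference between the positions of $u$ and $u'$. The last edge of the excursion costs $W/100$ and does not change position. So the excursion has length at least $\delta+0.01W$. On the other hand, $\varphi(u')-\varphi(u)\le\delta+0.002W$.

*Case 3: $v$ is short and $u'\in T$.* Put $\sigma=W/50$. The stalk has length at most $0.505\sigma$. The excursion starts within $0.001\sigma$ of $v$ and must leave the cell of an adjacent interval. To do so it must come within $0.001\sigma$ of the far endpoint of that interval. Its length is thus at least $0.998\sigma$.

*Case 4: $v$ is long and $u'\in T$.* Within the cell, the port of the interval itself is incident only to the stalk of $v$. So $u'$ has position at most $0.00002W$ or at least $0.999W$.

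If $u$ is a dock, the excursion begins with an edge of cost $W/100$ that does not change position. It is therefore longer than the rest of the stalk by at least $W/100$, and the rest of the stalk has length at most $0.4W$.

Otherwise $u$ is $v$ or one of its ports, so its position lies between $0.39998W$ and $0.401W$. The excursion then has length at least $0.39996W$. The whole stalk has length at most $0.399W+0.00078W=0.39978W$.

In each case the ratio exceeds $1+1/4000$. ∎
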